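\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}

\theoremstyle{plain}
\newtheorem{mth}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\bR}{\mathbf R}
\newcommand{\event}{\mathscr F_n}
\newcommand{\fld}{\mathcal E}
\newcommand{\Lap}{\Delta}
\newcommand{\dbar}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Spacing in planar $\beta$-ensembles]{Spacing in planar $\beta$-ensembles: repulsion, freezing and the Abrikosov lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a repulsion estimate for the planar Coulomb gas which is uniform in the number $n$ of particles and in the temperature. For $\mathrm{const.}\le\beta=o(\log n)$, the smallest gaps obey Poisson statistics up to a common scale factor, and $\beta\gtrsim\log n$ is necessary for uniform separation. For $1\ll\beta\ll\log n$, we deduce from the recently announced universal optimality of the triangular lattice that the spacing at every bulk point tends to that of the Abrikosov lattice. At lower temperatures, separation at the Abrikosov distance is impossible unless the logarithm of the equilibrium density is harmonic.
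\end{abstract}

\maketitle

Place $n$ unit charges in the plane at random, according to the law
\[
d\Prob=\frac1Z\,e^{-\beta H_n}\,dA^{\otimes n},\qquad
H_n=\sum_{j\ne k}\log\frac1{|\zeta_j-\zeta_k|}+n\sum_{j=1}^nQ(\zeta_j).
\]
Here $Q$ is a confining potential, $\beta>0$ is the inverse temperature, and $dA=dxdy/\pi$. Minimizers of $H_n$ are called Fekete configurations.

How close do neighbouring charges come? For $\beta>1$, Ameur \cite{A} proved a lower bound for the spacing near a given point. On the microscopic scale his bound is of order $n^{-1/(\beta-1)}$, and as $\beta\to\infty$ it gives the separation constant $1/(8\sqrt e)$. He conjectured that the right constant is the spacing of the triangular, or Abrikosov, lattice. Ameur and Romero \cite{AR} then proved that the whole system is uniformly separated when $\beta\gtrsim\log n$. For fixed $\beta$, Thoma \cite{T} found the correct order of the correlation functions at merging points, and of the smallest gaps. Limit laws for these gaps have been obtained in the determinantal case $\beta=1$, see \cite{SJ,C}.

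We determine here the joint law of the smallest gaps, up to scale, at all temperatures below the order $\beta\asymp\log n$. We also show that the Abrikosov prediction has different answers on the two sides of this threshold.

\section*{Formulation of results}

We write $\Lap=\partial\dbar$, and $\D_r(x)$ for the disc with centre $x$ and radius $r$; also $\D_r=\D_r(0)$ and $\D=\D_1$. The potential $Q:\C\to\R$ is smooth, with $\liminf_{\zeta\to\infty}Q(\zeta)/\log|\zeta|^2>1$. Its equilibrium measure is $d\sigma=\chi_S\Lap Q\,dA$, where $S$ is the droplet \cite{ST}. We fix $\beta_0>0$ and assume throughout that $\beta\ge\beta_0$ and that $n$ is large, depending on $Q$ and $\beta_0$.

Given a point $p$, define $r_n$ by $n\int_{\D_{r_n}(p)}\Lap Q\,dA=1$, whenever this is possible, and put
\[
z_j=r_n^{-1}(\zeta_j-p),\qquad V(z)=nQ(p+r_nz).
\]
As in \cite{A}, let $\event$ be the event that some $z_j$ lies in $\D$. On this event the \emph{spacing} at $p$ is
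\[
s_0=\min_{z_j\in\D}\,\min_{k\ne j}|z_j-z_k|.
\]

\begin{mth}\label{t1}
Suppose that $\Lap V\le K$ in $\D_4$. Then for $0<s\le K^{-1/2}$,
\[
\Prob(s_0\le s\mid\event)\le C\sqrt\beta\,s^2\big(Ks^2e^{1-Ks^2}\big)^\beta,
\]
where $C$ depends only on $\beta_0$ and on an upper bound for $K$.
\end{mth}

Neither $n$ nor $\Prob(\event)$ appears in this estimate. The proof uses $Q$ only near $p$, so it applies to all potentials of \cite{A}. The exponent $2\beta+2$ of $s$ is optimal; for fixed $\beta$ and without conditioning, it is due to Thoma \cite{T}. If $p$ is bounded and $\Lap Q(p)\ge\mathrm{const.}>0$, we may take $K=1+O(n^{-1/2})$. This gives Lieb's zero temperature constant $1$ (see \cite{NS}) at positive temperature.

\begin{cor}\label{c1}
At such points, for each $c<1$, we have $\Prob(s_0>c\mid\event)\to1$ as $\beta\to\infty$, uniformly for $n\ge n_0(c)$.
\end{cor}

Next, let $t_1\le t_2\le\cdots$ be the numbers $\sqrt n\,|\zeta_j-\zeta_k|$, $j<k$, in increasing order, and write
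\[
b=2\beta+2.
\]

\begin{mth}\label{t2}
\begin{enumerate}[label=(\roman*)]
\item There is $C=C(Q,\beta_0)$ such that for $0<s\le1$ and $k\ge1$,
\[
\Prob(t_1\le s)\le n(Cs)^b+ne^{-\beta n},\qquad
\Prob(t_k>s)\le\frac{k}{n(s/C)^b}+ne^{-\beta n}.
\]
\item Let $\beta_0\le\beta_n=o(\log n)$, and let $\Gamma_1<\Gamma_2<\cdots$ be a Poisson process of unit rate on $(0,\infty)$. For each $k$, as $n\to\infty$,
\[
\Big(\frac{t_1^b}{t_{k+1}^b},\dots,\frac{t_k^b}{t_{k+1}^b}\Big)\longrightarrow
\Big(\frac{\Gamma_1}{\Gamma_{k+1}},\dots,\frac{\Gamma_k}{\Gamma_{k+1}}\Big)\quad\text{in law.}
\]
\end{enumerate}
\end{mth}

For instance, $(t_1/t_2)^{2\beta+2}$ is asymptotically uniform on $(0,1)$, for every $Q$ and every fixed $\beta>0$. For fixed $\beta$, tightness of $n^{1/b}t_k$ was proved in \cite{T}. The uniformity in $\beta$ in (i) immediately gives the following.

\begin{cor}\label{c2}
There is $c>0$ with $\Prob(t_1>c)\to1$ if and only if $\liminf\beta_n/\log n>0$.
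\end{cor}

Sufficiency is from \cite{AR}. Necessity confirms, as far as separation is concerned, the freezing threshold conjectured there; the one-dimensional Gaussian case is treated in \cite{AMR}.

\smallskip

We turn to the optimal constant. Let $\Lambda$ be the triangular lattice with one point per unit of $dA$-measure. Its spacing is
\[
a=(2\pi/\sqrt3)^{1/2}=1.904\ldots
\]
(The value $2^{1/2}3^{-1/4}=a/\sqrt\pi$ printed in \cite{A} corresponds to one point per unit of Lebesgue measure.)

We call $Q$ \emph{regular} if $e^{-Q/2}$ is integrable, $\Lap Q>0$ on $S$, $\partial S$ is smooth, and $Q(\zeta)-\int\log|\zeta-\eta|^2d\sigma(\eta)$ attains its minimum only on $S$. These conditions give access to the local laws of Armstrong and Serfaty \cite{AS}.

In one place we use the following case of the planar Cohn--Kumar conjecture. It is contained in the main theorem of the recent preprint \cite{OA}.
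\begin{itemize}
\item[(U)] If $Y\subset\C$ is locally finite and $\#(Y\cap\D_R)/R^2\to1$, then for each $t>0$,
\[
\liminf_{R\to\infty}\frac1{R^2}\sum_{x\ne y\in Y\cap\D_R}e^{-t|x-y|^2}\ge\sum_{\lambda\in\Lambda\setminus\{0\}}e^{-t|\lambda|^2}.
\]
\end{itemize}

\begin{mth}\label{t3}
Let $Q$ be regular and fix $p\in\Int S$.
\begin{enumerate}[label=(\roman*)]
\item If $\beta\ge1$ and $|t|\le n^{1/50}$, the restrictions of $\{z_j\}$ and $\{z_j+t\}$ to the disc $|z|<n^{1/50}$ have laws within $C|t|\sqrt{\beta/\log n}$ of each other in total variation.
\item If $\beta_n\to\infty$ and $\beta_n=o(\log n)$, every limit point of the law of $\{z_j\}$ is stationary and minimizes the renormalized energy.
\item Granting \textup{(U)}, every such limit is almost surely a rotated translate of $\Lambda$. Consequently $\Prob(s_0>c\mid\event)$ tends to $1$ if $c<a$, and to $0$ if $c>a$.
\end{enumerate}
\end{mth}

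Only (iii) depends on (U). The point of the theorem is that $p$ is a prescribed location. For spatial averages, (ii) is in \cite{AS}, and crystallization at most points of a large torus, at zero temperature, has been announced in \cite{MS}. Translation invariance for fixed $\beta$ and uniform background is due to Lebl\'e \cite{L1,L2}.

In the regime $\beta\gtrsim\log n$ considered in \cite{A,AR}, the Abrikosov separation does not hold everywhere.

\begin{mth}\label{t4}
Let $Q$ be regular, and let $U$ be a disc with closure in $\Int S$ in which $\log\Lap Q$ is not harmonic. There are $\delta,\mu_0>0$ such that, with probability tending to $1$ as $n\to\infty$, uniformly for $\beta\ge\mu_0\log n$, two distinct particles in $U$ satisfy
\[
\sqrt{n\Lap Q(\zeta_j)}\,|\zeta_j-\zeta_k|<a-\delta.
\]
The same is true of every Fekete configuration with $n$ large.
\end{mth}

An example is $Q=|\zeta|^2+|\zeta|^4$. Covering $U$ by finitely many microscopic discs, we find for each large $n$ a point $p$ at which $\Prob(s_0>a-\delta/2\mid\event)$ does not tend to $1$ as $\beta\to\infty$. So part (i) of the corollary in \cite{A} cannot be extended to all $c<a$.

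\section*{Proofs of the main results}

The rescaled sample $X=(z_1,\dots,z_n)$ has density proportional to $e^{-\beta H}$, where $H=-\sum_{j\ne k}\log|z_j-z_k|+\sum V(z_j)$. We also regard $X$ as the measure $\sum\delta_{z_j}$, and write $\bR_m$ for its $m$-point function with respect to $dA$, with $\bR_0=1$. Functions act as distributions through $dA$, so that $\dbar(1/z)=\delta_0$. Constants never depend on $n$ or $\beta$.

Let $X^{j,z}$ be $X$ with $z_j$ replaced by $z$. The weighted Lagrange polynomials
\[
\ell_j(z)=e^{-(V(z)-V(z_j))/2}\prod_{k\ne j}\frac{z-z_k}{z_j-z_k}
\]
satisfy $|\ell_j(z)|^{2\beta}e^{-\beta H(X)}=e^{-\beta H(X^{j,z})}$. Exchanging the names of $z$ and $z_j$, as in \cite[Lemma 2]{A}, we get for every $G\ge0$
\begin{equation}\label{swap}
\E\int G(X,z)|\ell_j(z)|^{2\beta}dA(z)=\E\int G(X^{j,z},z_j)\,dA(z).
\end{equation}

Let $y=(y_1,\dots,y_m)$. Wherever $\Lap V\le K$, and for any $c\in\C$, the function
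\begin{equation}\label{sub}
x\mapsto\bR_{m+1}(x,y)\,|x-y_1|^{-2\beta}e^{\beta K|x-c|^2}
\end{equation}
is subharmonic, being an integral of exponentials of subharmonic functions. Suppose that $\Lap V\le K$ in $\D_R(x)$, where $R\le1$, and that $|x-y_1|\le R/4$. Taking $c=x$ and averaging over $\D_R(x)\setminus\D_{R/2}(x)$ gives
\begin{equation}\label{mv}
\bR_{m+1}(x,y)\le\frac2{R^2}\Big(\frac{16e^K|x-y_1|^2}{R^2}\Big)^\beta\int_{\D_R(x)}\bR_{m+1}(\cdot,y)\,dA.
\end{equation}
This is a form of the isotropic averaging of \cite{T}. The next lemma is a local version, uniform in $\beta$, of bounds found there.

\begin{lem}\label{dens}
If $\Lap V\le K$ in $\D_4(x_0)$, there is $C=C(\beta_0,K)$ such that
\[
\E\,X(\D_3(x_0))^2\le C,\qquad\int_{\D_3(x_0)}\bR_{m+1}(\cdot,y)\,dA\le C\,\bR_m(y).
\]
\end{lem}

\begin{proof}
Put $d(x)=4-|x-x_0|$ and $B_x=\D_{\kappa d(x)}(x)$, where $\kappa\le1/32$. Let $M=\sup_x\E X(B_x)^2\le n^2$. Integrating \eqref{mv}, with $m=1$ and $R=d(x)/4$, over $B_x\times B_x$ gives
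\[
\E\big[X(B_x)(X(B_x)-1)\big]\le32\kappa^2(1024e^K\kappa^2)^\beta\,\E\big[X(B_x)X(\D_{d(x)/2}(x))\big].
\]
The disc $\D_{d(x)/2}(x)$ is covered by $C\kappa^{-2}$ discs $B_{x'}$. By Cauchy--Schwarz, the right side is at most $C(1024e^K\kappa^2)^\beta M$, which is at most $M/2$ for a suitable $\kappa=\kappa(\beta_0,K)$. Thus $M\le M/2+\sqrt M$, so $M\le4$. A covering argument gives the first inequality.

We used only that $K|z|^2-V$ is subharmonic. This remains true for $V-\sum_i\log|z-y_i|^2$, and $n-m$ particles in that potential have the one-point function $\bR_{m+1}(\cdot,y)/\bR_m(y)$. The second inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Note that $K\ge1$, since $\int_\D\Lap V\,dA=1$. Put $\varphi(z)=(K|z|^2e^{1-K|z|^2})^\beta$ and fix $y\in\D$. By \eqref{sub}, the means of $\bR_2(x,y)/\varphi(x-y)$ over circles centred at $y$ increase with the radius. Hence
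\[
\int_{\D_s(y)}\bR_2(\cdot,y)\,dA\le\frac{\int_{\D_s}\varphi\,dA}{\int_{\D_2}\varphi\,dA}\int_{\D_2(y)}\bR_2(\cdot,y)\,dA\le C\sqrt\beta\,s^2\varphi(s)\,\bR_1(y).
\]
Here we used Lemma \ref{dens}, the fact that $\varphi$ increases on $[0,K^{-1/2}]$, and the bound $\int_0^1(ue^{1-u})^\beta du\ge c\beta^{-1/2}$. Integrating in $y$, with $N=X(\D)$, we get
\[
\Prob(\event,\ s_0\le s)\le C\sqrt\beta\,s^2\varphi(s)\,\E N.
\]
Lemma \ref{dens} also gives $\E N^2\le C\,\E N$. Since $(\E N)^2\le\E N^2\cdot\Prob(\event)$, we have $\E N\le C\,\Prob(\event)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}(i)]
We first confine the particles. Given the other points, $\zeta_1$ has density proportional to $|q|^{2\beta}e^{-\beta nQ}$, for a polynomial $q$ of degree $n-1$. For $|\zeta|\ge1$,
\[
|q(\zeta)|^{2\beta}\le|\zeta|^{2\beta n}\sup_\D|q|^{2\beta}\le|\zeta|^{2\beta n}\int_{\D_2}|q|^{2\beta}dA.
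\]
So that density is at most $e^{-\beta n(Q-\log|\zeta|^2-C)}$. By the growth of $Q$, there is $R_0$ such that all $\zeta_j$ lie in $\D_{R_0}$, except with probability $ne^{-\beta n}$.

For the rest of the proof of Theorem \ref{t2} we use the scaling $z=\sqrt n\,\zeta$. Put $B=\D_{R_0\sqrt n}$, and let $K$ bound $|\Lap Q|$ on $\D_{R_0+5}$. By \eqref{mv} and Lemma \ref{dens},
\begin{equation}\label{pair}
\int_{\D_s(y_1)}\bR_{m+1}(\cdot,y)\,dA\le(Cs)^b\,\bR_m(y),\qquad y_1\in B,\quad s\le1.
\end{equation}
The case $m=1$ gives the first estimate.

For the second we use the idea called mimicry in \cite{T}. Put
\[
w_{ij}(z)=e^{-\beta V(z)}\prod_{l\ne i,j}|z-z_l|^{2\beta},\quad\text{so that}\quad
|\ell_j(z)|^{2\beta}=\frac{|z-z_i|^{2\beta}w_{ij}(z)}{|z_j-z_i|^{2\beta}w_{ij}(z_j)}.
\]
Let $A$ be the event that $X\subset B$ and $t_k>s$. Covering $B$ by at most $n/2$ squares of diameter $C_1$, we find on $A$ at least $n/2$ pairs at distance at most $C_1$. Order each pair so that $w_{ij}(z_i)\ge w_{ij}(z_j)$. Since $w_{ij}(z)e^{\beta K|z-z_i|^2}$ is subharmonic,
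\[
\int_{\D_s(z_i)}|\ell_j|^{2\beta}dA\ge\frac{e^{-\beta K}s^b}{C_1^{2\beta}(\beta+1)}\ge(s/C)^b.
\]
Apply \eqref{swap} with $G$ the indicator of $\{X\in A,\ |z_j-z_i|\le C_1,\ |z-z_i|<s\}$, and sum over $i\ne j$. This gives
\[
\tfrac n2\,(s/C)^b\,\Prob(A)\le C_1^2\,\E J.
\]
Here $J$ counts the $(i,j)$ such that $|z_i-z_j|<s$ and $X\setminus\{z_j\}$ has fewer than $k$ pairs at distance at most $s$.

For such a $j$, deleting at most $k-1$ points makes $X\setminus\{z_j\}$ $s$-separated. By an area count, $z_j$ then has at most $k+8$ neighbours within distance $s$. So if $J>0$, then $X$ has at most $2k+7$ pairs at distance at most $s$. Hence $J\le18k$, and the second estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}(ii)]
Fix $k$ and $\eta>0$. By (i) there is a constant $A$ such that, with $\delta=An^{-1/b}$, we have $\Prob(t_{k+1}>\delta)\le\eta+o(1)$. Since $b=o(\log n)$, we have $\delta\to0$. Put $\rho=\delta^{1/2}$ and $T=\delta^{-1/4}$. Call $(i,j)$ \emph{close} if $i<j$, $z_i\in B$ and $|z_i-z_j|\le\delta$.

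We claim that, with probability $1-o(1)$, every close pair satisfies
\begin{equation}\label{good}
X(\D_{2\rho}(z_i))=2,\qquad\sup_{\D_\rho(z_i)}w_{ij}\le e^{bT}w_{ij}(z_j).
\end{equation}
By \eqref{pair}, the first condition fails with probability at most $n(C\delta)^b(C\rho)^b=(C^2A\rho)^b=o(1)$. For the second, Poisson's formula on circles of radii between $3/4$ and $1$ gives
\[
\sup_{\D_{1/2}(z_i)}\frac{w_{ij}}{w_{ij}(z_j)}\le C^b\,|z_j-z_i|^{2\beta}\int_{\D_1(z_i)}|\ell_j|^{2\beta}dA.
\]
By \eqref{swap} and Lemma \ref{dens}, the sum of the right sides over all close pairs has expectation at most $C^b\cdot Cn\delta^b\le(C'A)^b$. As $T\to\infty$, Markov's inequality proves the claim.

Under \eqref{good} we have $|\Lap\log w_{ij}|\le\beta K$ in $\D_\rho(z_i)$. Harnack's inequality then gives
\begin{equation}\label{grad}
|\nabla\log w_{ij}|\le Cb\,(T/\rho+\rho)\le C'b\,\delta^{-3/4}\quad\text{in }\D_\delta(z_i).
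\end{equation}

Let $I$ be a set of $k$ disjoint pairs of indices $i_m<j_m$. Let $Y$ be the sample with the $z_{j_m}$ deleted, and $t=t(Y)$ the smallest distance in $Y$. Call $Y$ \emph{admissible} if $t\le\delta$ and if, for each $m$,
\begin{itemize}
\item $z_{i_m}\in B$, and no other point of $Y$ lies in $\D_\rho(z_{i_m})$;
\item the weight $w_m(z)=e^{-\beta V(z)}\prod_{y\in Y\setminus\{z_{i_m}\}}|z-y|^{2\beta}$ satisfies $|\nabla\log w_m|\le C_kb\,\delta^{-3/4}$ in $\D_\delta(z_{i_m})$.
\end{itemize}
Let $A_I$ be the event that $Y$ is admissible and $r_m:=|z_{j_m}-z_{i_m}|<t$ for all $m$.

On $A_I$, each $z_{j_m}$ is at distance at least $\rho-2\delta>\delta$ from all particles except $z_{i_m}$. So $I$ consists of the $k$ closest pairs, and $t_{k+1}=t$. In particular the events $A_I$ are disjoint. Conversely, suppose that $X\subset B$, $t_{k+1}\le\delta$, and \eqref{good} holds for all close pairs. Then the $k+1$ closest pairs are disjoint, and \eqref{grad} shows that some $A_I$ occurs, if $C_k$ is large enough. Hence $\Prob(\bigcup A_I)\ge1-\eta-o(1)$.

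Condition on $A_I$, on $Y$, and on the directions of the $z_{j_m}-z_{i_m}$. The radii then have density proportional to $e^{g(r)}\prod r_m^{b-1}$ on $(0,t)^k$, where
\[
g=\sum_m\log w_m(z_{j_m})+2\beta\sum_{m<l}\log|z_{j_m}-z_{j_l}|,\qquad
\Big|\frac{\partial g}{\partial r_m}\Big|\le Cb\,\delta^{-3/4}.
\]
The variables $x_m=(r_m/t)^b$ have density proportional to $e^g$ on $(0,1)^k$, and
\[
|g(r)-g(t,\dots,t)|\le C\delta^{1/4}\sum_mb\,(1-r_m/t)\le C\delta^{1/4}\sum_m\log(1/x_m).
\]
So their density tends to $1$ in $L^1$, uniformly in the conditioning. The order statistics of $k$ independent uniform variables have the law of $(\Gamma_m/\Gamma_{k+1})_1^k$, and $\eta$ was arbitrary.
\end{proof}

From now on $Q$ is regular, and we rescale about a point $p$ in a fixed compact subset of $\Int S$. We use two results of \cite{AS}.
\begin{itemize}
\item[(A)] There are $R_1\ge1$ and $c>0$ such that $\Prob(X(\D_R(x))=0)\le e^{-\beta R^2}$ whenever $\beta\ge1$, $R\ge R_1$ and $|x|+R\le c\sqrt n$. (Theorem 1(2) there, with Markov's inequality, gives the bound $e^{C\beta R^2-c\beta R^4}$.)
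\item[(B)] Let $p$ be fixed, $\beta_n\to\infty$ and $1\ll R_n\ll\sqrt n$. Let $t$ be independent of $X$ and uniform in a square of side $R_n$ centred at $0$. Then every limit point of the law of $X+t$ minimizes the renormalized energy among stationary processes of intensity $dA$. (Theorem 3 and Corollary 1.2 there.)
\end{itemize}
The electric field of the sample is
\[
\fld(z)=\sum_j\frac1{z-z_j}-\partial V(z).
\]

\begin{lem}\label{field}
If $\rho\ge1$, $|x|+9\rho\le c\sqrt n$ and $z_j\in\D_\rho(x)$, then
\begin{equation}\label{det}
\int_{\D_1(x)}|\fld|\,dA\le C\rho^3+\frac C\rho\int_{\D_{9\rho}(x)}\log_+|\ell_j|\,dA.
\end{equation}
Moreover, $\E\big(\int_{\D_1(x)}|\fld|\,dA\big)^2\le C$ for $\beta\ge1$ and $|x|\le c\sqrt n/2$.
\end{lem}

\begin{proof}
The function $v=\log|\ell_j|^2+K|z-z_j|^2$ is subharmonic in $\D_{8\rho}(z_j)$ and vanishes at $z_j$. By the Riesz decomposition and the mean value inequality,
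\[
\int_{\D_{2\rho}(z_j)}|\nabla v|\,dA\le\frac C\rho\int_{\D_{8\rho}(z_j)}|v|\,dA\le\frac{2C}\rho\int_{\D_{8\rho}(z_j)}v_+\,dA.
\]
Since $\partial\log|\ell_j|^2=\fld-1/(z-z_j)$, this gives \eqref{det}.

Call the left side of \eqref{det} $I$. We have $(\log_+|\ell_j|)^4\le C|\ell_j|^{2\beta}$ for $\beta\ge1$. By \eqref{swap} and Lemma \ref{dens},
\[
\E\sum_{z_j\in\D_\rho(x)}\int_{\D_{9\rho}(x)}|\ell_j|^{2\beta}dA=\rho^2\,\E X(\D_{9\rho}(x))\le C\rho^4.
\]
H\"older's inequality therefore gives $\E[I^4;\,X(\D_\rho(x))\ge1]\le C\rho^{12}$. Split according to the least dyadic $\rho\ge R_1$ for which $\D_\rho(x)$ is occupied. By Cauchy--Schwarz and (A), the values $\rho\le c\sqrt n/20$ contribute at most $C\sum\rho^6e^{-\rho^2/8}+C$ to $\E I^2$. The remaining event has probability at most $e^{-c'n}$, and $I\le Cn$ always.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}(i)]
We follow the Mermin--Wagner strategy of deforming a translation slowly into the identity, cf.\ \cite{FP,L1,L2}. After a rotation, $t$ is real. Put $L=n^{1/20}$ and $\eps=1/\log L$. Let $\alpha(z)=\alpha_0(\eps\log|z|)$, where $\alpha_0$ is smooth, equals $1$ on $(-\infty,1/2]$ and vanishes on $[1,\infty)$. With $z=u+iv$ and $\nabla^\perp=(\partial_v,-\partial_u)$, define
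\[
\psi=\nabla^\perp(v\alpha),\qquad\chi=(\psi\cdot\nabla)\psi,\qquad\chi_0=\nabla^\perp(\alpha v\,\partial_u\alpha).
\]
We identify vectors with complex numbers. The fields $\psi$ and $\chi_0$ are divergence free and vanish outside $\D_L$, and $\psi=1$ on $\D_{\sqrt L}$. A computation gives
\[
\vartheta:=\chi-\chi_0=v(\nabla^\perp\alpha\cdot\nabla)\psi-v(\partial_u\alpha)\nabla^\perp\alpha.
\]
Consequently
\begin{equation}\label{om}
|D\psi|\le C\eps/(1+|z|),\qquad|D\vartheta|\le C\eps^2/(1+|z|)^2.
\end{equation}

Let $\Phi_t$ be the flow of $\psi$, and let $H',H''$ be the $t$-derivatives of $H(\Phi_tX)$ at $t=0$. They are bounded functions of $X$. As $\Phi_t$ preserves area, $\int e^{-\beta H\circ\Phi_t}$ is constant in $t$. Differentiating, we get $\E H'=0$ and $\beta\,\E H'^2=\E H''$. The $L^1$ distance between the densities of $X$ and $\Phi_tX$ is thus at most
\[
|t|\,\beta\,\E|H'|\le|t|\,(\beta\,\E H'')^{1/2}.
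\]
In the disc under consideration, $\Phi_tX$ coincides with $X+t$. It remains to prove that $\E H''\le C\eps$.

Let $\mu$ be the rescaled measure $n\sigma$, with its density changed to $1$ on $\D_{2L}$. By Frostman's theorem, in that disc,
\[
V(z)=\int\log|z-w|^2d\mu(w)+W(z)+\mathrm{const.},
\]
where $W(z)=\int_{\D_{2L}}\log|z-w|^2(\Lap V-1)(w)\,dA(w)$. There $\Lap V-1=O(Ln^{-1/2})$ and $\nabla\Lap V=O(n^{-1/2})$. So the first two derivatives of $W$ are $O(L^2n^{-1/2})$ in $\D_{3L/2}$.

Put $\nu=X-\mu$. Since $\Phi_t$ preserves $\mu$,
\[
H(\Phi_tX)-H(X)=-\iint_{x\ne y}\log\Big|\frac{\Phi_tx-\Phi_ty}{x-y}\Big|\,d\nu\,d\nu+X(W\circ\Phi_t-W).
\]
Write $[f](x,y)=(f(x)-f(y))/(x-y)$. Differentiating twice and using Lemma \ref{dens}, we find
\[
\E H''=\E\re\iint_{x\ne y}([\psi]^2-[\chi])\,d\nu\,d\nu+O(L^4n^{-1/2}).
\]
The identity $\E H'=0$, applied to the flow of $\chi_0$, shows that $\E\re\iint[\chi_0]\,d\nu\,d\nu=O(L^4n^{-1/2})$. As $L^4n^{-1/2}=o(\eps)$, we are left with the kernel $k=[\psi]^2-[\vartheta]$.

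We claim that
\begin{equation}\label{ker}
\Big|\iint_{x\ne y}k\,d\nu\,d\nu\Big|\le C\sum_q\frac{\eps^2}{(1+|x_q|)^2}\Big(1+X(q)+\int_q|\fld|\,dA\Big)^2,
\end{equation}
where $q$ runs over the squares of a unit grid with centres $|x_q|\le L+3$. By Lemmas \ref{dens} and \ref{field}, the right side has expectation $O(\eps^2\log L)=O(\eps)$. So \eqref{ker} completes the proof.

To prove it, take a smooth $\theta$ equal to $1$ on $\D_{1/2}$ and vanishing outside $\D$. By \eqref{om}, the contribution of $\theta(x-y)k$ is bounded by the right side of \eqref{ker}. The rest, $\tilde k=(1-\theta(x-y))k$, is smooth. In each variable it is holomorphic near infinity and vanishes there. Two applications of the Cauchy--Pompeiu formula give
\[
\iint\tilde k\,d\nu\,d\nu=\iint\dbar_x\dbar_y\tilde k\;\fld_0(x)\fld_0(y)\,dA\,dA,\qquad\fld_0(z)=\int\frac{d\nu(w)}{z-w}.
\]
In $\D_{2L}$ we have $\fld_0=\fld+\partial W$. Off the diagonal,
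\[
\dbar_x\dbar_y[\vartheta]=0,\qquad\dbar_x\dbar_y[\psi]^2=-\frac{2\,\dbar\psi(x)\,\dbar\psi(y)}{(x-y)^2}.
\]
Let $\gamma$ be a smooth radial probability density supported in $\D_{1/2}$, and put $\mathcal B=(\mathrm{p.v.}\,z^{-2})*\gamma*\gamma$. This function is bounded and equals $z^{-2}$ for $|z|\ge1$. Hence
\[
\dbar_x\dbar_y\tilde k=-2\,\dbar\psi(x)\,\dbar\psi(y)\,\mathcal B(x-y)+O\big(\eps^2(1+|x|)^{-2}\big),
\]
where the error vanishes unless $|x-y|\le1$ and $|x|\le L+1$. The error is again controlled by the right side of \eqref{ker}. For the main term, put $f=\fld_0\,\dbar\psi$. The Beurling transform is bounded on $L^2$, so
\[
\Big|\iint\mathcal B(x-y)f(x)f(y)\,dA\,dA\Big|\le C\|f*\gamma\|_2^2\le C\sum_q\Big(\int_q|f|\,dA\Big)^2.
\]
Together with \eqref{om}, this proves \eqref{ker}.
\end{proof}

We recall the renormalized energy of a stationary process $P$ of intensity $dA$, see \cite{LS}. Let $\sigma_\eta$ be the uniform probability measure on the circle $|z|=\eta$. Up to normalization, the energy is the minimum of
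\[
\lim_{\eta\to0}\big(\E|F_\eta(0)|^2-c_\eta\big)
\]
over stationary random fields $F$ with $\operatorname{div}F=X-dA$. Here $F_\eta$ is the truncated field, with divergence $(X-dA)*\sigma_\eta$, and $c_\eta$ does not depend on $P$. The next proof uses the heat kernel decomposition of Petrache and Serfaty \cite{PS}.

\begin{lem}\label{uniq}
Assume \textup{(U)}. If $P$ is a stationary minimizer whose points are $1$-separated, then $P$-almost every configuration is a rotated translate of $\Lambda$.
\end{lem}

\begin{proof}
Let $S_P$ be the spectral measure of $X-dA$, and let $\kappa_P$ be the mean measure of the other points as seen from a typical point. Let $S_\Lambda,\kappa_\Lambda$ be the same objects for the uniformly translated lattice. Comparing the spectral measures of $F_\eta$ and of its divergence, we get $S_P(\{0\})=0$ and
\[
\E|F_\eta(0)|^2\ge\int|\hat\sigma_\eta(\xi)|^2|\xi|^{-2}\,dS_P(\xi).
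\]
Equality holds for the lattice with its periodic gradient field. Let $g_t(z)=e^{-|z|^2/4t}/4t$, and put
\[
D_\eta(t)=\int|\hat\sigma_\eta|^2e^{-t|\xi|^2}\,d(S_P-S_\Lambda)=\int g_t*\sigma_\eta*\sigma_\eta\,d(\kappa_P-\kappa_\Lambda).
\]
Since $P$ is a minimizer, $\limsup_{\eta\to0}\int_0^\infty D_\eta\,dt\le0$. For $\eta\le1/4$ we have $D_\eta(t)\ge-Ce^{-ct}$: use the first expression when $t\ge1$ and the second when $t\le1$. By Fatou's lemma,
\[
\int_0^\infty D(t)\,dt\le0,\qquad D(t):=\int g_t\,d(\kappa_P-\kappa_\Lambda).
\]

On the other hand, $S_P(\{0\})=0$ and the ergodic theorem show that almost every sample has density $1$. Applying (U) to the samples and taking expectations gives $D(t)\ge0$. Thus $D\equiv0$.

By uniqueness for the Laplace transform, $\kappa_P$ and $\kappa_\Lambda$ have the same image under $z\mapsto|z|$. So almost surely no two points are closer than $a$, and the mean number of neighbours at distance $a$ is six. Since no point can have more than six, every point has exactly six. This forces a triangular lattice.
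\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}(ii) and (iii)]
The laws of $X$ are tight by Lemma \ref{dens}. Choose $R_n\to\infty$ with $R_n^2\beta_n/\log n\to0$. By (i), $X$ has the same limit points as the randomly translated process in (B). This proves (ii).

By Corollary \ref{c1} and stationarity, every limit is $1$-separated, so Lemma \ref{uniq} applies. The limit meets $\D$ with positive probability and almost surely has no point on $\partial\D$. At such lattices the spacing is a continuous function of the configuration, with value $a$. This proves (iii).
\end{proof}

For Theorem \ref{t4} we need a rigidity statement. Call a pair $(X,\fld)$ \emph{balanced} if
\begin{itemize}
\item $X=\{z_j\}\subset\C$ is $a$-separated;
\item $\fld+\bar z$ is meromorphic with pole set $X$, and $\fld(z)-1/(z-z_j)\to0$ as $z\to z_j$, for each $j$;
\item $\sup_x\int_{\D_1(x)}|\fld|\,dA<\infty$.
\end{itemize}
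By Cauchy's estimates, $\fld$ is uniformly smooth once the nearby poles are subtracted. So the translates of a balanced pair form a precompact family, and all their limits are balanced.

\begin{lem}\label{rig}
If $(X,\fld)$ is balanced, then $X$ is a rotated translate of $\Lambda$.
\end{lem}

\begin{proof}
Put $\nu=X-dA=\dbar\fld$ and $T=\mathrm{p.v.}\,\fld^2$. Near $z_j$ we have $\fld^2=(z-z_j)^{-2}+O(1)$, whence $\dbar T=-2\fld-\partial X$. Therefore
\begin{equation}\label{ward}
2\nu(f)=-\langle T,\dbar^2f\rangle-\nu(\Lap f).
\end{equation}
Take $f(z)=f_1(z/R)$, where $f_1\ge0$ is a test function equal to $1$ on $\D$. Then $\nu(\Lap f)=-\int\fld\,\dbar\Lap f\,dA=O(1/R)$ and $\langle T,\dbar^2f\rangle=O(1)$. So $\nu(f)=O(1)$. In particular $X$ is not empty.

We next use the classical covering proof of Thue's packing theorem. No point lies in three of the discs $\D_\rho(z_j)$, where $\rho=a/\sqrt3$. If the discs about $z_j$ and $z_k$ meet, their common lens has half-angle $\alpha_{jk}=\arccos(|z_j-z_k|/2\rho)\le\pi/6$. Its $dA$-measure is $2\rho^2h(\alpha_{jk})/\pi$, where $h(\alpha)=\alpha-\sin\alpha\cos\alpha$. Also $\sum_k\alpha_{jk}\le\pi$. Since $h$ is strictly convex on $[0,\pi/6]$ and $h(0)=0$,
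\[
1+e_j:=\rho^2-\frac{\rho^2}\pi\sum_kh(\alpha_{jk})\ge\rho^2\Big(1-\frac6\pi h(\pi/6)\Big)=1.
\]
Moreover, $e_j=0$ only if $z_j$ has six neighbours at distance $a$. Thus $X$ is a triangular lattice if all $e_j$ vanish.

The integral of $f$ over the union of the discs is the sum over the discs minus the sum over the lenses. Each lens is symmetric about the midpoint of its pair, so Taylor's formula produces no first order terms. We obtain
\[
\int f\,dA\ge\sum_j(1+e_j)f(z_j)+\sum_jB_j\cdot D^2f(z_j)-C/R.
\]
The $B_j$ are bounded symmetric matrices which depend continuously, and covariantly under rotations, on the configuration near $z_j$. Hence
\begin{equation}\label{exc}
\sum_je_jf(z_j)\le-\nu(f)-\sum_jB_j\cdot D^2f(z_j)+C/R.
\end{equation}
The right side is bounded as $R\to\infty$, so $\sum e_j<\infty$. We show that the right side in fact tends to $0$.

Any limit $(X',\fld')$ of translates of $(X,\fld)$ by vectors tending to infinity has all $e_j=0$. So $X'$ is a triangular lattice. By Liouville's theorem, $\fld'$ is determined by $X'$ and inherits its symmetries. In particular $T'=\mathrm{p.v.}\,\fld'^2$ is periodic, and its mean is zero by the sixfold symmetry.

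For the same reason, $B_j$ tends to a fixed multiple of the identity as $|z_j|\to\infty$. Since $D^2f$ vanishes in $\D_R$ and $X(\Lap f)=\nu(\Lap f)\to0$, the sum on the right of \eqref{exc} tends to $0$. Finally, if $\gamma_M$ is a radial mollifier of width $M$, then
\[
\langle T,\dbar^2f\rangle=\int(T*\gamma_M)\,\dbar^2f\,dA+O(M/R).
\]
Here $\limsup_{z\to\infty}|T*\gamma_M(z)|\le\|T'*\gamma_M\|_\infty$, which tends to $0$ as $M\to\infty$. So $\nu(f)\to0$ by \eqref{ward}, and all $e_j$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Fix a large constant $R_2$. Consider the following properties of a configuration.
\begin{enumerate}[label=(\alph*)]
\item $\sqrt{n\Lap Q(\zeta_j)}\,|\zeta_j-\zeta_k|\ge a-\delta$ for all distinct particles in $U$.
\item Every disc of radius $R_2/\sqrt n$ centred in $U$ contains a particle.
\item $\log|\ell_j|\le\delta$ on $U$ whenever $\zeta_j\in U$.
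\end{enumerate}
We claim that they are incompatible if $\delta$ is small and $n$ is large.

Otherwise they hold along a sequence with $n\to\infty$ and $\delta\to0$. Rescale about any points $p_n$ in a compact subset of $U$. By (b), (c) and \eqref{det}, the fields $\fld$ are bounded in $L^1$ on unit discs. In $\D_1(z_j)$, the function $\log|\ell_j|^2$ has bounded Laplacian and is at most $2\delta$, and it vanishes at $z_j$. The gradient estimate on $\D_{\sqrt\delta}(z_j)$ shows that its $\partial$-derivative at $z_j$ is $O(\sqrt\delta)$. This derivative is the value of $\fld-1/(z-z_j)$ at $z_j$. Since $\Lap V\to1$, a subsequence converges to a balanced pair. By Lemma \ref{rig}, the limit configuration is a triangular lattice.

Let $U'$ be a smaller concentric disc. Join particles whose rescaled distance is less than $3a/2$. As the $p_n$ were arbitrary, for large $n$ this triangulates a neighbourhood of $\overline{U'}$. Each vertex in $U'$ has degree six, and the triangles are uniformly close to equilateral, with sides $(1+o(1))a/\sqrt{n\Lap Q}$.

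Map one triangle affinely, preserving orientation, onto an equilateral triangle of side $a/\sqrt n$, and continue across edges. There is no monodromy about a vertex of degree six, and $U'$ is simply connected. We obtain Lipschitz maps $f_n:U'\to\C$ such that, uniformly, $\dbar f_n\to0$ and the Jacobians tend to $\Lap Q$. After subtracting constants, a subsequence converges uniformly to a holomorphic $f$. Weak continuity of the Jacobian gives $|f'|^2=\Lap Q$. So $\log\Lap Q$ is harmonic in every such $U'$, a contradiction. The claim is proved, and we fix $\delta$ accordingly.

It remains to check (b) and (c) when $\beta\ge\mu_0\log n$, where $\mu_0=\max(2,2/\delta)$. By (A) and a union bound over $O(n)$ discs, (b) fails with probability $O(1/n)$. For (c), use the scaling $z=\sqrt n\,\zeta$, and let $\Omega$ be the image of a slightly larger disc than $U$. By \eqref{swap},
\[
\E\sum_{z_j\in\Omega}\int_\Omega|\ell_j|^{2\beta}dA\le Cn^2.
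\]
So all these integrals are at most $n^3$, with probability $1-O(1/n)$. The mean value inequality on discs of radius $\beta^{-1/2}$ then gives $|\ell_j|^{2\beta}\le C\beta n^3$ on $U$. This implies (c) for large $n$.

A Fekete configuration satisfies $|\ell_j|\le1$. It also satisfies (b), by (A): for fixed $n$, each neighbourhood of a minimizer has probability $e^{-o(\beta)}$ as $\beta\to\infty$.
\end{proof}

\section*{Concluding remarks}

Theorem \ref{t2} gives the order of the smallest gaps and the limit law of their ratios. We have not proved that $n^{1/b}t_1$ itself converges in law, as it does for $\beta=1$ \cite{C}. We expect the missing scale factor to be governed by the value of $\bR_2(x,y)/|x-y|^{2\beta}$ on the diagonal. If several phases coexist, this value may depend on the phase.

\smallskip

Theorems \ref{t3} and \ref{t4} leave two questions open. When $\beta\gtrsim\log n$, we do not know whether the spacing at a \emph{fixed} bulk point tends to $a$, since the exceptional points in Theorem \ref{t4} may move with $n$. We also do not know the best constant valid at all points. For the potentials of Theorem \ref{t4} it is at least $1$ and strictly less than $a$. In particular, we have not decided whether the smaller number $2^{1/2}3^{-1/4}$ printed in \cite{A} is admissible in that regime.

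\smallskip

That a non-uniform density should force defects in the crystal is a familiar idea in physics, see \cite{MM}. Lemma \ref{rig} is what turns it into a statement about separation. The obstruction disappears when $\log\Lap Q$ is harmonic, and the bulk separation of Fekete points for $Q=|\zeta|^2$ remains to be determined.

\begin{thebibliography}{99}

\bibitem{A} Y. Ameur, \emph{Repulsion in low temperature $\beta$-ensembles}, Comm. Math. Phys. 359 (2018); arXiv:1701.04796.

\bibitem{AMR} Y. Ameur, F. Marceca, J. L. Romero, \emph{Gaussian beta ensembles: the perfect freezing transition and its characterization in terms of Beurling--Landau densities}, arXiv:2205.15054.

\bibitem{AR} Y. Ameur, J. L. Romero, \emph{The planar low temperature Coulomb gas: separation and equidistribution}, Rev. Mat. Iberoam. 39 (2023); arXiv:2010.10179.

\bibitem{AS} S. Armstrong, S. Serfaty, \emph{Local laws and rigidity for Coulomb gases at any temperature}, Ann. Probab. 49 (2021); arXiv:1906.09848.

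\bibitem{C} C. Charlier, \emph{Smallest gaps of the two-dimensional Coulomb gas}, arXiv:2507.23502.

\bibitem{FP} J. Fr\"ohlich, C. Pfister, \emph{On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems}, Comm. Math. Phys. 81 (1981).

\bibitem{L1} T. Lebl\'e, \emph{The two-dimensional one-component plasma is hyperuniform}, arXiv:2104.05109.

\bibitem{L2} T. Lebl\'e, \emph{DLR equations, number-rigidity and translation-invariance for infinite-volume limit points of the 2DOCP}, arXiv:2410.04958.

\bibitem{LS} T. Lebl\'e, S. Serfaty, \emph{Large deviation principle for empirical fields of Log and Riesz gases}, Invent. Math. 210 (2017).

\bibitem{MM} A. Mughal, M. A. Moore, \emph{Topological defects in the crystalline state of one-component plasmas of nonuniform density}, Phys. Rev. E 76 (2007).

\bibitem{MS} C. B. Muratov, T. M. Simon, \emph{Rigidity of the Abrikosov lattice}, arXiv:2612.10083.

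\bibitem{OA} OpenAI, \emph{Universal optimality of the triangular lattice}, preprint, September 2026, github.com/openai/math.

\bibitem{PS} M. Petrache, S. Serfaty, \emph{Crystallization for Coulomb and Riesz interactions as a consequence of the Cohn--Kumar conjecture}, Proc. Amer. Math. Soc. 148 (2020).

\bibitem{NS} S. Rota Nodari, S. Serfaty, \emph{Renormalized energy equidistribution and local charge balance in 2D Coulomb systems}, Int. Math. Res. Not. (2015).

\bibitem{ST} E. B. Saff, V. Totik, \emph{Logarithmic potentials with external fields}, Springer, 1997.

\bibitem{SJ} D. Shi, Y. Jiang, \emph{Smallest gaps between eigenvalues of random matrices with complex Ginibre, Wishart and universal unitary ensembles}, arXiv:1207.4240.

\bibitem{T} E. Thoma, \emph{Overcrowding and separation estimates for the Coulomb gas}, Comm. Pure Appl. Math. 77 (2024); arXiv:2210.05902.

\end{thebibliography}

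\end{document}
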